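\documentclass[12pt]{amsart}
\usepackage{amssymb,amsmath,amsfonts}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem*{Borel}{Borel's Formula}

\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{example}[theorem]{Example}

\def\Z{\mathbb{Z}}
\def\R{\mathbb{R}}
\def\C{\mathbb{C}}
\def\F{\mathbb{F}}
\def\P{\mathbb{P}}
\def\tX{\widetilde X}
\def\tE{\widetilde E}

\DeclareMathOperator{\Sk}{Sk}
\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\Log}{Log}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\GL}{GL}

\begin{document}

\title{Calabi--Yau manifolds that collapse to non-manifolds}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We show that neither the essential skeleton of a maximal degeneration of Calabi--Yau manifolds nor the Gromov--Hausdorff limit of their Ricci-flat metrics need be a topological $n$-manifold. There are examples with holonomy $SU(n)$ and fundamental group $\Z/2$ in every odd dimension $n \geq 5$, obtained as free quotients of hypersurfaces in toric varieties. For simply connected crepant resolutions of finite quotients of such hypersurfaces, we prove that the skeleton is a sphere, as predicted by Kontsevich and Soibelman.
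\end{abstract}

\maketitle

\tableofcontents

\section{Introduction}

Let $X$ be a smooth projective family of complex $n$-folds $X_t$ with trivial canonical bundle, over a punctured curve with local parameter $t$. The \emph{essential skeleton} $\Sk(X)$ is the dual complex of the central fiber of a minimal dlt model; see Section~\ref{skeleta} for an intrinsic description. It is a deformation retract of the Berkovich space of $X$ over $\C(\!(t)\!)$, and so has the homotopy type of the dual complex of any model with simple normal crossings \cite{NX}. The degeneration is \emph{maximal} if $\Sk(X)$ has dimension $n$.

Suppose the degeneration is maximal, fix a polarization $L$, and let $\omega_t$ be the Ricci-flat K\"ahler metric on $X_t$ in the class $c_1(L)/|\log |t||$. Li and Tosatti proved that the diameters of these metrics stay bounded away from zero and infinity \cite[Theorem~1.1]{LT}. Every sequence $t_i \rightarrow 0$ therefore has a subsequence along which $(X_t, \omega_t)$ converges in the Gromov--Hausdorff sense, and we call the resulting compact metric space a \emph{collapsed limit} of $X$.

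Conjectures of Kontsevich and Soibelman \cite{KS01, KS06}, Gross and Wilson \cite{GW}, and Todorov identify both of these spaces with the base of the Strominger--Yau--Zaslow fibration. In a common formulation, recalled in \cite[\S 1]{LT}, the collapsed limit is an $n$-dimensional affine manifold with singularities in codimension two, homeomorphic to $\Sk(X)$. In the sense of Gross and Siebert \cite{GS}, such a space is a topological manifold, and only its affine structure is singular. Nicaise and Xu proved that $\Sk(X)$ is always a closed pseudo-manifold \cite[\S 4.1]{NX}. To our knowledge, it has remained open whether the skeleton, or the collapsed limit, must be a manifold. We give a negative answer to both questions.

\begin{theorem} \label{main}
For every odd $n \geq 5$ there is a polarized maximal degeneration $X$ of Calabi--Yau $n$-folds, with holonomy $SU(n)$ and fundamental group $\Z/2$, that has the following properties.
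\begin{enumerate}
\item The skeleton $\Sk(X)$ is homeomorphic to the join $\R\P^3 * S^{n-4}$. It is simply connected, and is not homotopy equivalent to any closed manifold.
\item No collapsed limit of $X$ is a topological $n$-manifold.
\end{enumerate}
\end{theorem}

\noindent Both conclusions persist after finite base change, so $X$ may be taken to have semistable reduction. The two parts are proved independently, and neither proof identifies the collapsed limit with the skeleton. Recent work of Blum and Liu \cite{BL} and Li \cite{Li} gives special Lagrangian fibrations on regions of almost full measure, but the failure in (2) takes place outside such regions. We detect it by determining which symmetries of $X_t$ survive in the limit, using estimates modeled on those of \cite{LT}. The surviving group has a subgroup that fixes a point and that, by Smith theory, cannot act faithfully with a fixed point on an $n$-manifold.

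Part (1) is a special case of the following result, which gives torsion of every prime order.

\begin{theorem} \label{lens}
Let $p$ be a prime, and let $0 \leq k \leq m$ be integers, both even if $p = 2$, such that $n = m(p-1) - 1$ is at least three. There is a maximal degeneration $X$ of Calabi--Yau $n$-folds, with holonomy $SU(n)$ and fundamental group $\Z/p$, such that
\[
\Sk(X) \cong \Lambda * S^{(m-k)(p-1) - 1},
\]
where $\Lambda$ is the quotient of $S^{k(p-1)-1}$ by a free linear action of $\Z/p$. The deformation type of the fibers does not depend on $k$.
\end{theorem}

\noindent In particular, for $p = 2$, a single deformation type has maximal degenerations with $(n+1)/2$ different homotopy types of skeleta. Two of these are $S^n$ and $\R\P^n$, and the others fail Poincar\'e duality.

Finite quotients of spheres are known to occur as dual complexes for singular varieties. The basic example, suggested by Koll\'ar, is the quotient of an algebraic torus by inversion, whose boundary complex is a real projective space \cite[Example~2.5]{Payne}; see \cite{KX} for many others. We make such actions free by adding a translation along the compact torus, which does not change the action on the skeleton. The same device is familiar for flat manifolds, where Bettiol, Derdzinski, and Piccione showed that every closed flat orbifold is a collapsed limit \cite{BDP}. In dimension three, the free quotients that we degenerate are well known \cite{CD}.

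When the fibers are simply connected and have holonomy $SU(n)$, the skeleton is conjectured to be $S^n$. It is known to be a simply connected rational homology sphere \cite{NX, KLSV}, and Koll\'ar and Xu proved the conjecture for $n \leq 3$, and for $n = 4$ when the minimal model has simple normal crossings \cite{KX}. Theorem~\ref{main} shows that it is not enough to assume that the skeleton is simply connected. In Section~\ref{simply connected} we prove the conjecture for the class of quotients from which our examples are drawn. The toric pencils in the statement are defined in Section~\ref{skeleta}.

\begin{theorem} \label{sphere}
Let $\tX$ be a toric pencil, let $\Gamma$ be a finite group of symmetries that preserve its volume form, and let $X \rightarrow \tX / \Gamma$ be a fiberwise projective crepant resolution. If the fibers of $X$ are simply connected, then $\Sk(X)$ is homeomorphic to $S^n$.
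\end{theorem}

\begin{remark}
We do not settle the sphere conjecture for arbitrary simply connected fibers. Our examples are also consistent with the weaker prediction of \cite{KS06} that the limit contains a dense open affine manifold whose complement has codimension at least two. They show that topological singularities must be allowed along that complement. In even dimensions, holonomy $SU(n)$ forces the fibers to be simply connected, which accounts for the parity condition in Theorem~\ref{main}.
\end{remark}

\subsection{Notation} All varieties are over $\C$, and we freely remove finitely many points from the base curve. We write $*$ for the join of topological spaces, with the convention that $S^{-1}$ is empty. In estimates, $C$ is a positive constant that does not depend on $t$, and $|t|$ is sufficiently small.

\section{Skeleta of quotients and toric pencils} \label{skeleta}

Let $\Omega$ be a relative volume form on $X$, and let $E$ be a prime divisor on a normal birational model of the total space, with $\ord_E(t) > 0$. The valuation $\ord_E / \ord_E(t)$ is a point of the Berkovich space, and its \emph{weight} is
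\begin{equation} \label{weight}
\frac{1 + \ord_E (\Omega \wedge dt/t)}{\ord_E(t)}.
\end{equation}
The essential skeleton is the closure of the set of such points of minimal weight \cite{KS06, MN}. It is a compact set of valuations on the function field, with the topology of pointwise convergence. The identification with the dual complex of a minimal model is proved in \cite[\S 3.3]{NX}.

The following lemma is standard; Brown and Mazzon use a version of it to study symmetric products \cite{BM}.

\begin{lemma} \label{quotient}
Let $\tX$ and $X$ be families as above, and suppose $X$ is birational over the base to the quotient of $\tX$ by a finite group $G$. If the volume form of $X$ pulls back to that of $\tX$, then $\Sk(X) \cong \Sk(\tX)/G$.
\end{lemma}

\begin{proof}
In a finite extension of function fields, divisorial valuations restrict and extend to divisorial valuations. If $\ord_{\tE}$ restricts to $e \cdot \ord_E$ then, by the Riemann--Hurwitz formula, passing from $E$ to $\tE$ multiplies both the numerator and the denominator of (\ref{weight}) by $e$. So restriction preserves weights. It is continuous, and hence maps the compact set $\Sk(\tX)$ onto $\Sk(X)$. The fibers are orbits, because $G$ acts transitively on the extensions of a valuation.
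\end{proof}

Let $P$ be a smooth toric Fano variety of dimension $n + 1 \geq 4$, with dense torus $T$ and cocharacter lattice $N$. Let $s$ be the anticanonical section that cuts out the boundary $\partial P$, and let
\[
\eta = d\log z_1 \wedge \cdots \wedge d\log z_{n+1}
\]
be the invariant volume form on $T$. Choose an anticanonical section $F$ whose zero locus is smooth and contains no $T$-fixed point. The associated \emph{toric pencil} is the family
\[
\tX_t = \{ s + tF = 0 \} \subset P.
\]
All but finitely many members are smooth. By the Lefschetz theorem they are simply connected and have $h^{i,0} = 0$ for $0 < i < n$, so their holonomy is $SU(n)$ \cite{Beauville}. The total space is birational to $P$, with $t = -s/F$, and the Poincar\'e residue gives a relative volume form $\Omega$ such that $\Omega \wedge dt/t = \pm \eta$.

By a \emph{symmetry} of the pencil we mean an automorphism $h$ of $P$ that preserves $T$ and the rational function $F/s$. Its restriction to $T$ is the composition of a translation with a group automorphism, and we write $\overline h \in \GL(N)$ for the latter. Note that $h^* \Omega = \det(\overline h)\, \Omega$. For $u \in N_\R$, let $v_u$ be the corresponding monomial valuation.

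\begin{proposition} \label{toric}
The skeleton of a toric pencil is the $n$-sphere
\[
\Sigma = \{ u \in N_\R \ : \ v_u(\partial P) = 1 \},
\]
and a symmetry $h$ acts on it by $\overline h$.
\end{proposition}

\begin{proof}
The numerator of (\ref{weight}) is the log discrepancy of $E$ with respect to $(P, \partial P)$. This is nonnegative, and is zero exactly when $E$ is toric. The center of $v_u$ contains a $T$-fixed point, so $v_u(F) = 0$. Therefore $v_u(t) = v_u(\partial P)$, which is positive for $u \neq 0$, and the divisorial points of minimal weight are the rational points of $\Sigma$. The last assertion holds because translations fix every monomial valuation.
\end{proof}

\begin{remark} \label{base change}
Near a $T$-fixed point there are \'etale coordinates in which $t = y_1 \cdots y_{n+1}$. After the base change $t = (t')^e$, the total space has the toric local model $(t')^e = y_1 \cdots y_{n+1}$, with a single stratum over each stratum of $\partial P$. Its monomial valuations are still determined by their values on the $y_i$. So the skeleton is again $\Sigma$, with the same action of the symmetries, and none of the quotients computed below is affected by base change.
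\end{remark}

\section{Free quotients and lens spaces} \label{free}

Let $x_j$, for $j \in \Z/p$, be homogeneous coordinates on $\P^{p-1}$, and let $\zeta$ be a primitive $p$th root of unity. The linear maps
\[
\sigma : x_j \mapsto x_{j+1} \quad \mbox{and} \quad \tau : x_j \mapsto \zeta^j x_j
\]
have the same $p$ distinct eigenvalues, so they are conjugate and each has $p$ fixed points in $\P^{p-1}$. However, $\tau$ is a translation of the dense torus, while $\sigma$ acts on the real cocharacter space by the reduced regular representation.

\begin{proof}[Proof of Theorem~\ref{lens}]
Let $P = (\P^{p-1})^m$, and let $g$ act by $\sigma$ on the first $k$ factors and by $\tau$ on the others. Let $V$ be the space of $g$-invariant polynomials of multidegree $(p, \ldots, p)$. The product of the coordinates on one factor is fixed by $\sigma$ and multiplied by $(-1)^{p-1}$ by $\tau$. Since $(m-k)(p-1)$ is even, $s$ lies in $V$. Furthermore, $V$ has no base points, because it contains $l_1^p \cdots l_m^p$ whenever each $l_i$ is a linear eigenform on the $i$th factor.

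By Bertini's theorem, a general $F \in V$ has a smooth zero locus that avoids the $T$-fixed points and the $p^m$ fixed points of $g$. Let $\tX$ be the toric pencil given by any $F \in V$ with these properties. Then $g$ is a symmetry, and generates a group of order $p$ that acts freely on $\tX_t$ for all but finitely many $t$. It preserves $\Omega$, since
\[
\det(\overline g) = (-1)^{k(p-1)} = 1.
\]
So $X_t = \tX_t / \langle g \rangle$ is smooth, with trivial canonical bundle and fundamental group $\Z/p$. Its holonomy is contained in $SU(n)$ and contains that of $\tX_t$, and hence equals $SU(n)$. The smooth free quotients of members of $V$ form a connected family and, since $\sigma$ and $\tau$ are conjugate, this family does not depend on $k$.

By Lemma~\ref{quotient} and Proposition~\ref{toric}, $\Sk(X)$ is the quotient of the sphere in $N_\R$ by $\overline g$. Now $N_\R$ is the sum of $k$ copies of the reduced regular representation, on which $\Z/p$ acts freely away from the origin, and a trivial representation of dimension $(m-k)(p-1)$. The sphere in a direct sum is the join of the spheres in the summands, and the theorem follows.
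\end{proof}

\begin{corollary} \label{duality}
If $k(p-1) \geq 4$ and $k < m$, then $\Sk(X)$ is simply connected and is not homotopy equivalent to a closed manifold.
\end{corollary}

\begin{proof}
The skeleton is an iterated suspension of the connected space $\Lambda$, so it is simply connected. The lens space $\Lambda$ has dimension at least three, and has homology $\F_p$ in each degree up to its dimension. Therefore
\[
H_n(\Sk(X); \F_p) \cong H_{n-1}(\Sk(X); \F_p) \cong \F_p.
\]
A closed manifold of this homotopy type would be orientable of dimension $n$, and Poincar\'e duality would give $H_{n-1} \cong H^1 = 0$.
\end{proof}

The same construction gives smooth affine examples.

\begin{example}
For $m \geq 5$, let $U$ be the quotient of $(\C^*)^m$ by the free involution
\[
(z_1, \ldots, z_m) \mapsto (z_1^{-1}, \ldots, z_4^{-1}, -z_5, \ldots, -z_m).
\]
The form $\eta$ descends, so $U$ is a smooth affine log Calabi--Yau variety. The corresponding quotient of $(\P^1)^m$ has isolated singularities. Away from them its boundary has simple normal crossings, with dual complex $\R\P^3 * S^{m-5}$. Each singular point lies in the interior of a four-dimensional stratum and is resolved by one blowup, which attaches a cone over a simplex to the dual complex. The homotopy type of the boundary complex does not depend on the compactification \cite[Theorem~1.1]{Payne}, so no boundary complex of $U$ is homotopy equivalent to a closed manifold.
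\end{example}

\section{Symmetries of collapsed limits} \label{limits}

We now take $p = 2$, $k = 4$, and $m = n + 1 = 4 + 2r$, with $r \geq 1$, and choose $F$ to have many symmetries. Let $z_1, \ldots, z_m$ be the torus coordinates on $P = (\P^1)^m$. Let $W$ be the group of signed permutations, generated by the permutations of $z_1, \ldots, z_4$ and the inversions $\iota_i : z_i \mapsto z_i^{-1}$ for $i \leq 4$. Set $\iota = \iota_1 \iota_2 \iota_3 \iota_4$. Divide the remaining coordinates into $r$ pairs, and let $a_j$, $b_j$, and $\tau_j$ be the commuting involutions that act on the $j$th pair by
\[
a_j(z, z') = (z', z), \quad b_j(z,z') = (1/z', 1/z), \quad \tau_j(z,z') = (-z, -z').
\]
Together with $W$, they generate a group $\Gamma \cong W \times (\Z/2)^{3r}$. The involution of Section~\ref{free} is the central element $g = \iota\, \tau_1 \cdots \tau_r$.

\begin{lemma}
The anticanonical sections $F$ such that $F/s$ is $\Gamma$-invariant have no common zero.
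\end{lemma}

\begin{proof}
The pencil spanned by $z$ and $z^2 + 1$ on $\P^1$ has no base points, and neither does the net spanned by $zz'$, $z^2 z'^2 + 1$, and $z^2 + z'^2$ on $\P^1 \times \P^1$. Given a point of $P$, choose a member $q$ of the pencil that vanishes at none of its first four coordinates. Multiply $q(z_1) \cdots q(z_4)$ by a member of the net for each remaining pair, chosen not to vanish at the point. The ratio of this product to $s$ is $\Gamma$-invariant.
\end{proof}

Let $F$ be a general section as in the lemma. It satisfies the conditions in the proof of Theorem~\ref{lens}, and $X = \tX / \langle g \rangle$ is the family of Theorem~\ref{main}. We polarize it by the descent $L$ of $\mathcal{O}(2, \ldots, 2)$. By the uniqueness of Ricci-flat metrics, $\Gamma$ acts on $(X_t, \omega_t)$ by isometries. For $h \in \Gamma$, let
\[
\delta_t(h) = \max_{x \in X_t} \, d(x, hx).
\]

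\begin{proposition} \label{displacement}
If $\overline h \in \{1, \overline \iota\}$, then $\delta_t(h)$ tends to zero with $t$. Otherwise $\delta_t(h)$ is bounded away from zero.
\end{proposition}

We prepare for the proof by describing the volume measure and a comparison form. Write $\omega_t$ also for the pullback metric on $\tX_t$, and let $\mu_t$ be its volume, normalized to have total mass one. Set $\ell = |\log |t||$, and define
\[
\Log : T \rightarrow \R^m, \qquad \Log_i(z) = - \log |z_i| / \ell.
\]
Then $\Log \circ\, h = \overline h \circ \Log$ for $h \in \Gamma$, and $\Sigma$ is the sphere $\sum |u_i| = 1$.

\subsection{The volume measure} Each $T$-fixed point is the origin of a chart with coordinates $w_i = z_i^{\pm 1}$, in which $s = w_1 \cdots w_m$ and $F(0) \neq 0$. Put $y_1 = -w_1/F(w)$, and $y_i = w_i$ for $i \geq 2$. These are coordinates on a small polydisc, independent of $t$, whose intersection with $\tX_t$ is
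\[
U_t = \{ y_1 \cdots y_m = t \}.
\]
The compact connected torus $K = \{ \lambda \in (S^1)^m : \prod \lambda_i = 1\}$ acts on $U_t$ by scaling the $y_i$, and preserves the flat K\"ahler form
\[
\beta_t = \ell^{-2} \sum_{i \geq 2} \sqrt{-1}\, d\log y_i \wedge d\log \overline y_i.
\]
In polar coordinates one sees that $\int_{U_t} \beta_t^n$ is comparable to $\ell^{-n}$. If $\nu_t$ is the probability measure on $U_t$ proportional to $\beta_t^n$, then $\Log_* \nu_t$ converges to the normalized Lebesgue measure on the corresponding facet of $\Sigma$.

Since $\omega_t$ is Ricci-flat, $\mu_t$ is proportional to $|\Omega|^2$. Boucksom and Jonsson proved that, in the hybrid space of a model with simple normal crossings, these measures converge to a sum of Lebesgue measures on the maximal faces of the skeleton \cite[Theorem~A]{BJ}. Take such a model that agrees with our pencil near the $T$-fixed points. By Proposition~\ref{toric}, the maximal faces correspond to these points. Hence
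\begin{equation} \label{full mass}
\mu_t \Big( \bigcup U_t \Big) \rightarrow 1,
\end{equation}
where the union is over the $2^m$ fixed points. On $U_t$, the form $\Omega$ is the product of $d\log y_2 \wedge \cdots \wedge d\log y_m$ with a fixed holomorphic unit on the polydisc. Together with (\ref{full mass}), this gives
\begin{equation} \label{comparable}
C^{-1} \nu_t \leq \mu_t|_{U_t} \leq C \nu_t.
\end{equation}

\subsection{A comparison form} Fix a smooth compactly supported function $\psi \geq 0$ on $\R$ that is equal to one on $[-2,2]$, and let
\[
\theta_t = \ell^{-2} \sum_{i=1}^m \psi(\Log_i z) \, \sqrt{-1}\, d\log z_i \wedge d\log \overline z_i.
\]
Each summand is pulled back from a smooth semipositive form on $\P^1$ whose integral is a fixed constant times $\ell^{-1}$. So $\theta_t$ is closed and semipositive, and its class on $\tX_t$ is a fixed multiple of the class of $\omega_t$. Therefore
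\begin{equation} \label{cohomological}
\int_{\tX_t} \omega_t \wedge \theta_t^{n-1} \leq C \ell^{-n} \quad \mbox{and} \quad \int_{\tX_t} (\tr_{\omega_t} \theta_t) \, d\mu_t \leq C.
\end{equation}

\begin{proof}[Proof of Proposition~\ref{displacement}]
The elements with $\overline h \in \{1, \overline \iota\}$ are generated by $g$ and the $\tau_j$. Since $g$ acts trivially on $X_t$, for the first assertion it suffices to show that the maximal displacement of $\tau_j$ on $\tX_t$ tends to zero.

In each chart, $\tau_j$ fixes $w_1$ and $F(w)$, so it acts on $U_t$ by changing the signs of two of the $y_i$. Hence it agrees there with $\exp(\xi)$, for a fixed element $\xi$ of the Lie algebra of $K$. Regarded as a vector field, $\xi$ satisfies $|\xi|_{\beta_t} \leq C/\ell$. On $U_t$ we have $|t| \leq |y_i| \leq 1$, and so $\beta_t \leq \theta_t$. The first inequality in (\ref{cohomological}) now gives
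\[
\int_{U_t} |\xi|^2_{\omega_t} \, d\nu_t \ \leq \ \frac{C}{\ell^2} \int_{U_t} (\tr_{\beta_t} \omega_t) \, d\nu_t \ \leq \ \frac{C}{\ell^2} \cdot \frac{\int_{\tX_t} \omega_t \wedge \theta_t^{n-1}}{\int_{U_t} \beta_t^n} \ \leq \ \frac{C}{\ell^2}.
\]
The flow of $\xi$ joins $x$ to $\tau_j x$ in unit time and preserves $\nu_t$. So the mean of $d(x, \tau_j x)$ with respect to $\nu_t$ is at most $C/\ell$. By (\ref{full mass}), (\ref{comparable}), and the diameter bound, it follows that
\[
\int_{\tX_t} d(x, \tau_j x) \, d\mu_t \rightarrow 0.
\]
The integrand is $2$-Lipschitz and, by Bishop--Gromov comparison, every ball of radius $\epsilon \leq 1$ has measure at least $\epsilon^{2n}/C$. So the integrand tends to zero uniformly, as required.

Now suppose $\overline h \notin \{1, \overline \iota\}$. Choose a point $u \in \Sigma$ such that $\overline h u$ is different from $u$ and $\overline \iota u$. There is a smooth $\overline \iota$-invariant function $\chi : \R^m \rightarrow [0,1]$, supported in $[-2,2]^m$, that is equal to one near $u$ and to zero near $\overline h u$. The function $\rho = \chi \circ \Log$ extends by zero to a smooth $g$-invariant function on $\tX_t$, and so descends to $X_t$. We take $L^2$ norms with respect to the normalized volume. By (\ref{comparable}) and the convergence of $\Log_* \nu_t$, we have
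\begin{equation} \label{moved}
\| \rho \circ h - \rho \|_2 \geq C^{-1}.
\end{equation}
Moreover $\sqrt{-1}\, \partial \rho \wedge \overline \partial \rho \leq C \theta_t$, so $\| d\rho \|_2 \leq C$ by the second inequality in (\ref{cohomological}).

Let $\rho_\epsilon$ be the result of applying the heat flow on $X_t$ to $\rho$ for time $\epsilon$. The spectral theorem gives $\| \rho - \rho_\epsilon \|_2 \leq \sqrt{\epsilon}\, \| d\rho \|_2$. Since the Ricci curvature is nonnegative, we also have the pointwise bound $|d\rho_\epsilon| \leq \| \rho \|_\infty / \sqrt{2\epsilon}$ \cite[Theorem~4.7.2]{BGL}. As $h$ is an isometry, it follows that
\[
\| \rho \circ h - \rho \|_2 \ \leq \ 2 \| \rho - \rho_\epsilon \|_2 + \| \rho_\epsilon \circ h - \rho_\epsilon \|_\infty \ \leq \ C \sqrt{\epsilon} + \frac{\delta_t(h)}{\sqrt{2\epsilon}}.
\]
For $\epsilon$ small and independent of $t$, comparison with (\ref{moved}) bounds $\delta_t(h)$ from below.
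\end{proof}

\section{An obstruction from Smith theory} \label{smith}

Let $A$ be an elementary abelian $2$-group that acts on an $\F_2$-cohomology manifold $M$ and fixes a point $x$. By Smith theory, the fixed set of each subgroup $H$ is again an $\F_2$-cohomology manifold. We write $d(H)$ for its dimension at $x$.

\begin{Borel}[{\cite[Chapter~XIII]{Borel}}]
With notation as above,
\[
\dim M - d(A) = \sum_{[A:H] = 2} \big( d(H) - d(A) \big).
\]
\end{Borel}

\begin{lemma} \label{basis}
Let $G$ be a finite group that acts faithfully on a connected topological $n$-manifold $M$ and fixes a point. If $A \cong (\Z/2)^n$ is a normal subgroup, then the dual $\F_2$-vector space $A^\vee$ has a basis that is permuted by $G$.
\end{lemma}

\begin{proof}
Let $B \subset A^\vee$ be the set of nonzero characters whose kernels $H$ satisfy $d(H) > d(A)$ at the fixed point $x$. This set is permuted by $G$, and has at most $n$ elements, by Borel's Formula. It remains to show that $B$ spans.

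Suppose $a \in A$ is in the kernel of every element of $B$. Applying Borel's Formula to the action of $A$ on the fixed set $M^a$ gives
\[
d(\langle a \rangle) - d(A) = \sum_{H \ni a} \big( d(H) - d(A) \big) = n - d(A).
\]
So the component of $M^a$ through $x$ has dimension $n$. It is closed, and it is open by invariance of domain for cohomology manifolds. Hence $a$ acts trivially, and $a = 1$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{main}]
Let $X$ be the family of Section~\ref{limits}. Part (1) follows from Theorem~\ref{lens} and Corollary~\ref{duality}.

Let $Z$ be a collapsed limit. It is a length space, and hence connected. After passing to a subsequence, the isometric actions of the finite group $\Gamma$ converge to an action on $Z$. By Proposition~\ref{displacement}, an element $h$ acts trivially on $Z$ if and only if $\overline h \in \{1, \overline \iota\}$.

Let $R \cong (\Z/2)^{n-4}$ be the group generated by $a_1, \ldots, a_r$ and $b_1, \ldots, b_{r-1}$. Then $W \times R$ fixes every point of the curve
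\[
\{ (1, \ldots, 1, z, z) \ : \ z \in \P^1 \} \subset P.
\]
The ample divisor $\tX_t$ meets this curve. So $W \times R$ has a fixed point in each $X_t$, and therefore in $Z$. Since $h \mapsto \overline h$ is injective on $W \times R$, the group
\[
G = W / \langle \iota \rangle \times R
\]
acts faithfully on $Z$, with a fixed point.

Let $A_0 \subset W/\langle \iota \rangle$ be the normal subgroup generated by the products $\iota_i \iota_j$ and the Klein four-group of permutations. Modulo $\iota$, the products $\iota_i \iota_j$ with $i \neq j$ correspond to the three partitions of $\{1,2,3,4\}$ into two pairs, and the four-group preserves each of these partitions. So $A_0 \cong (\Z/2)^2 \times (\Z/2)^2$, and
\[
A = A_0 \times R \cong (\Z/2)^n
\]
is normal in $G$.

Consider the action by conjugation of $\gamma = (1\,2\,3)\, \iota_4$ on $A$. It is trivial on $R$. It has no nonzero fixed vector in $A_0$, because $\gamma^4 = (1\,2\,3)$ cyclically permutes the nonzero elements of both factors. Therefore, on $A^\vee$,
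\begin{equation} \label{kernel}
\ker (\gamma - 1)^2 = \ker (\gamma - 1).
\end{equation}
On the other hand, $\gamma^3 = \iota_4$ conjugates $(1\,2)(3\,4)$ to $\iota_3 \iota_4 (1\,2)(3\,4)$. So $\gamma$ acts on $A^\vee$ with even order.

If $Z$ were an $n$-manifold then, by Lemma~\ref{basis}, $\gamma$ would permute a basis of $A^\vee$, and this permutation would have a cycle of even length. Let $v$ be the sum of every second vector in that cycle. Then $(\gamma - 1) v$ is the sum of the whole cycle, which is nonzero and fixed by $\gamma$. This contradicts (\ref{kernel}), and proves (2).
\end{proof}

\section{Simply connected quotients} \label{simply connected}

We conclude by proving Theorem~\ref{sphere}. Recall that the \emph{age} of a linear map of finite order with eigenvalues $e^{2 \pi i \alpha_j}$, for $0 \leq \alpha_j < 1$, is $\sum \alpha_j$. A \emph{rotation} is a real linear map of finite order whose fixed space has codimension two.

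\begin{lemma} \label{age}
Let $h$ be a symmetry of finite order of a toric pencil that preserves $\Omega$. If $h$ fixes a point $x$ of a smooth member $\tX_t$, and has age at most one on $T_x \tX_t$, then $\overline h$ is the identity or a rotation.
\end{lemma}

\begin{proof}
Let $c$ be the codimension of the fixed space of $\overline h$ in $N_\R$, which is even because $\det (\overline h) = 1$. Let $O$ be the torus orbit through $x$, and let $N' \subset N$ be the sublattice spanned by the rays of the corresponding cone. The action on $T_x O$ is the complexification of the action on $(N/N')_\R$, so its age is half the codimension of the fixed space in $(N/N')_\R$.

The normal space to $O$ is a sum of lines, which $h$ permutes in the same way as the rays. A cycle of length $e$ contributes $e - 1$ to the codimension of the fixed space in $N'_\R$. Its eigenvalues on the normal space are the $e$th roots of some $e^{2 \pi i \alpha}$, with $0 \leq \alpha < 1$, so it contributes $\alpha + (e-1)/2$ to the age. Hence the age of $h$ on $T_x P$ is at least $c/2$. Passing to the hyperplane $T_x \tX_t$ lowers the age by less than one, so $c < 4$.
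\end{proof}

\begin{proof}[Proof of Theorem~\ref{sphere}]
Fix a general $t$. Since $\Gamma$ preserves $\eta$, no nontrivial element fixes a divisor in $T$ pointwise. So $\Gamma$ is the Galois group of the function field of $\tX_t$ over that of $X_t$. Because $X_t$ is smooth and simply connected, purity of the branch locus shows that $\Gamma$ is generated by the inertia groups of the divisorial valuations $\ord_{\tE}$ lying over prime divisors of $X_t$.

Each such group has a generator of age at most one, by the usual argument from the McKay correspondence \cite{IR, Yamagishi}, which we recall. Say the inertia group has order $e$. The volume form of $X_t$ vanishes nowhere, so $\tE$ has log discrepancy $e$ over $\tX_t$. Let $h$ be the generator that multiplies a uniformizer by $\exp(2 \pi i / e)$, to first order. It fixes every point $x$ in the center of $\tE$ on $\tX_t$. Choose local coordinates $u_1, \ldots, u_n$ at $x$ with $h^* u_j = \exp(2 \pi i c_j / e)\, u_j$ and $0 \leq c_j < e$. Then $\ord_{\tE}(u_j)$ is nonnegative and congruent to $c_j$ modulo $e$, so
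\[
e \ \geq \ \sum \ord_{\tE}(u_j) \ \geq \ \sum c_j.
\]
This says that $h$ has age at most one at $x$.

By Lemma~\ref{age}, the image $\overline \Gamma$ of $\Gamma$ in $\GL(N_\R)$ is generated by rotations. Lange, extending work of Mikha\^{\i}lova, proved that the quotient of a real vector space by a finite group generated by rotations is a PL manifold \cite{Lange}. The link $\Sigma / \overline \Gamma$ of the origin is therefore a sphere. By Lemma~\ref{quotient} and Proposition~\ref{toric}, this link is $\Sk(X)$.
\end{proof}

\end{document}
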